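\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\cc}{\mathbb C}
\newcommand{\rr}{\mathbb R}
\newcommand{\mc}{\mathcal}
\newcommand{\pl}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\vp}{\varphi}
\newcommand{\til}{\widetilde}
\newcommand{\cjg}{\langle}
\newcommand{\cjd}{\rangle}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Inverse problems for systems on an unknown surface]{Inverse Boundary Problems for Systems on an Unknown Surface: Local Data and Critical Coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
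We prove that the Cauchy data of a connection Laplacian plus potential, measured on any nonempty open part of the boundary of a compact surface, determine the surface, the conformal class of the metric, the Hermitian connection and the potential, up to gauge. The metric is only bounded measurable, the connection is in $L^2$, and the potential is in $L^1$ and is nonnegative up to a term with form bound less than one. Every matrix potential in $L\log L$ is allowed. Uniqueness fails at form bound one, and in $L(\log L)^t$ for every $t<1$. We also identify up to gauge systems with additional, non-Hermitian, first order terms in $L^p$, $p>2$.
\end{abstract}
\maketitle

\section*{Introduction}

The main theorem of Albin, Guillarmou, Tzou and Uhlmann \cite{AGTU} says that, on a known Riemann surface, the Cauchy data of $\nabla^*\nabla+V$ on the whole boundary determine $\nabla$ and $V$ up to gauge. It requires a connection in a H\"older--Sobolev class $C^r\cap W^{s,p}$ and $V\in W^{1,q}$, $q>2$. Here we prove that Cauchy data on an arbitrarily small boundary arc determine:\\
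1) the surface and the conformal class of a bounded measurable metric,\\
2) a Hermitian connection in $L^2$ and a potential in a sharp subclass of $L^1$ (up to unitary gauge),\\
3) the whole operator (up to gauge) when arbitrary first order terms in $L^p$, $p>2$, are added.

\subsection{Connection Laplacians on surfaces}
Let $M$ be a smooth compact connected surface with nonempty boundary, orientable or not. Let $g$ be a measurable metric, uniformly comparable to a smooth one. Let $E\to M$ be a smooth Hermitian bundle of rank $n$. Such a bundle is trivial, and we measure regularity in a smooth unitary trivialization. Let $\nabla=d+A$ be a Hermitian connection with $A\in L^2$.

We call a section $V$ of ${\rm End}(E)$ \emph{admissible} if $V=V^++V^0$, where $V^+,V^0\in L^1$, $V^+$ is Hermitian and nonnegative, and for some $a<1$ and $C>0$
\begin{equation}\label{adm}
\int_M|V^0|\,|f|^2\le a\int_M|df|^2+C\int_M|f|^2,\qquad f\in H^1(M).
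\end{equation}
Here $|V^0|$ is the operator norm, and $V^0$ need not be Hermitian. By Trudinger's inequality and the density of bounded functions in $L\log L$, any $V^0\in L\log L$ satisfies \eqref{adm} for every $a>0$. The operator $L=\nabla^*\nabla+V$ is defined by the form
\[
Q(u,v)=\int_M\cjg\nabla u,\nabla v\cjd+\cjg Vu,v\cjd
\quad\text{on}\quad
\mc H=\{u\in L^2;\ \nabla u\in L^2,\ \cjg V^+u,u\cjd\in L^1\}.
\]
If $u\in\mc H$ and $Lu=0$ in the interior, its Neumann value $\mc Nu$ is the distribution on $\pl M$ given by $v|_{\pl M}\mapsto Q(u,v)$, $v\in C^\infty(M,E)$. For a nonempty open set $\Gamma\subset\pl M$, the local Cauchy data space is
\[
\mc C^\Gamma_L:=\{(u|_\Gamma,\mc Nu|_\Gamma);\ u\in\mc H,\ Lu=0,\ \supp(u|_{\pl M})\subset\Gamma\}.
\]
We say that $(M_1,E_1)$ and $(M_2,E_2)$ \emph{share} $\Gamma$ if nonempty open subsets of $\pl M_1$ and $\pl M_2$, both called $\Gamma$, are identified by a diffeomorphism covered by a smooth unitary bundle map. A \emph{conformal map} $\kappa:M_1\to M_2$ is a quasiconformal homeomorphism with $\kappa^*g_2=Jg_1$ a.e., for a function $J>0$.

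\begin{theorem}\label{main}
For $j=1,2$, let $\nabla_j$ be an $L^2$ Hermitian connection and $V_j$ an admissible potential on $E_j\to(M_j,g_j)$, and let $L_j=\nabla_j^*\nabla_j+V_j$. Assume that $(M_1,E_1)$ and $(M_2,E_2)$ share $\Gamma$ and that $\mc C^\Gamma_{L_1}=\mc C^\Gamma_{L_2}$. Then there are a conformal map $\kappa:M_1\to M_2$ and a unitary bundle map $F:E_1\to\kappa^*E_2$ of class $H^1$, both equal to the identity on $\Gamma$, such that
\[
\kappa^*g_2=Jg_1,\qquad \nabla_1=F^{-1}(\kappa^*\nabla_2)F,\qquad V_1=JF^{-1}(\kappa^*V_2)F.
\]
\end{theorem}

Zero may be a Dirichlet eigenvalue. If the surface and the metric are fixed, then $\kappa=\Id$. If moreover the connections are continuous, then $dF=FA_1-A_2F$ gives $F\in C^1$. Thus Theorem \ref{main} contains the main theorem of \cite{AGTU}.

The conditions $A\in L^2$ and $V\in L^1$ say exactly that both terms of $Q$ are integrable on smooth sections. The remaining condition on $V$ is sharp in the following sense.

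\begin{theorem}\label{sharp}
On the Euclidean unit disc there is a scalar potential $V^0\le0$ which lies in $L(\log L)^t$ for all $t<1$, satisfies \eqref{adm} for all $a>1$, and has the following property: for every $V'\in L^\infty$, the full Cauchy data space of $d^*d+V^0+V'$ on $H^1$ is $\{0\}$. In particular $V^0$ and $V^0+1$ have the same Cauchy data.
\end{theorem}

\subsection{General second order systems}
Let $\alpha,\beta\in L^p(M,T^*M\otimes{\rm End}(E))$ with $p>2$, and consider
\begin{equation}\label{gen}
L=(\nabla+\beta)^*(\nabla+\alpha)+V,\qquad
Q(u,v)=\int_M\cjg(\nabla+\alpha)u,(\nabla+\beta)v\cjd+\cjg Vu,v\cjd .
\end{equation}
We define $\mc H$ and $\mc C_L^\Gamma$ as before. This class contains all matrix drift terms in $L^p$ and all potentials that are divergences of $L^p$ fields.

\begin{theorem}\label{general}
Let $L_1,L_2$ be of the form \eqref{gen}, with all other assumptions as in Theorem \ref{main}. Then there are a conformal map $\kappa:M_1\to M_2$ and a bundle map $F:E_1\to\kappa^*E_2$ with $F,F^{-1}\in H^1\cap L^\infty$, both equal to the identity on $\Gamma$, which conjugate $L_1$ and $L_2$. That is, identifying the surfaces by $\kappa$,
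\[
Q_2(Fu,(F^*)^{-1}v)=Q_1(u,v)
\]
for all $u,v\in H^1\cap L^\infty$ with compact support in the interior.
\end{theorem}

\subsection{State of the art}
For scalar potentials on planar domains with full data, uniqueness is due to Bukhgeim \cite{Bu}, who introduced holomorphic phases with a critical point. It was extended to $L^p$ for $p>2$ in \cite{BIY} and for $p>4/3$ in \cite{BTW}. The range $p>1$ was obtained recently by C\^arstea--Wang \cite{CW} and by Feizmohammadi \cite{Fe}. Theorem \ref{main} enlarges the class of potentials even in that setting.

With local data on a known domain or surface, potentials were identified by Imanuvilov--Uhlmann--Yamamoto \cite{IUY} and Guillarmou--Tzou \cite{GT1}. General scalar second order operators in planar domains are treated in \cite{IUY2}, and planar systems by Imanuvilov--Yamamoto \cite{IY}. For line bundles on a known surface, Tzou \cite{Tz} extended the full data result of \cite{GT2} to local data, with connections in $W^{3,p}$ and potentials in $W^{2,p}$. All these local results require derivatives of the coefficients.

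An unknown surface was recovered from the data of $\Delta_g$ by Lassas--Uhlmann \cite{LU} and Belishev \cite{Be}. C\^arstea--Liimatainen--Tzou \cite{CLT} recovered a smooth surface together with a smooth scalar potential from full data, leaving aside partial data and first order terms. In dimensions at least three, the preprint \cite{OA} announces the determination of a smooth metric and a smooth rank two unitary connection from one boundary patch. We do not consider the Dirac systems which are also studied in \cite{AGTU}.

Our proof uses neither a first order factorization nor stationary phase. We show directly that two solutions with the same Cauchy data vanish at the same regular points. To see this, we cut the solutions along a closed curve through a saddle point of a harmonic weight, and estimate the jump. The argument gains a power of the large parameter $\tau$. We can therefore afford a Carleman estimate which loses $\tau^{o(1)}$, and such an estimate holds at the critical regularity.

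Several ingredients are borrowed. Harmonic Morse weights and their convexification come from \cite{Bu,IUY,GT1}, reflection across the inaccessible boundary from \cite{Is,Tz}, and the use of isothermal coordinates from \cite{Sy,ALP}. Reading the complex structure from the growth rates of solutions is the idea of \cite{CLT}. Weights adapted to the coefficients are familiar in unique continuation, see \cite{KT}. The cutting argument is in the spirit of Carleman's formula for analytic continuation.

In Section \ref{s1} we pass to a closed Riemann surface with an involution. Section \ref{s2} contains the Carleman estimate and its consequences. Theorems \ref{main} and \ref{general} are proved together in Section \ref{s3}, and Theorem \ref{sharp} in Section \ref{s4}.

\section{Reduction to a closed Riemann surface}\label{s1}

Until the end of Section \ref{s3}, $L$ has the form \eqref{gen}. We write $\Delta=-d^*d$, and we view $Lu$ as the antilinear functional $Q(u,\cdot)$ on $\mc H$. The adjoint $L^*$ belongs to the same class as $L$.

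\subsection{The energy space}
Set
\[
e(u)=|\nabla u|^2+\cjg V^+u,u\cjd+(|V^0|+|\alpha|^2+|\beta|^2)|u|^2,\qquad
\mu=|A|^2+|V^+|+|V^0|+|\alpha|^2+|\beta|^2 .
\]
Then $\mu\in L^1$, and we write $\mu(B)=\int_B\mu$. Since $A$ is skew-Hermitian and $V^+\ge0$,
\begin{equation}\label{pt}
\big|d|u|\big|\le|\nabla u|,\qquad e(u)\le C(|du|^2+\mu|u|^2),\qquad |Vu|\le C\mu^{1/2}e(u)^{1/2}.
\end{equation}
If $u\in\mc H$ then $|u|\in H^1$, so $u\in L^s$ for all $s<\infty$ and $du=\nabla u-Au\in L^q$ for all $q<2$. Thus $u$ has a trace. We give $\mc H$ the Hilbert norm $(\int e(u)+|u|^2)^{1/2}$; it embeds compactly in $L^2$. The function $|\alpha|^2+|\beta|^2\in L^{p/2}$ satisfies \eqref{adm} with $a$ arbitrarily small. Applying \eqref{adm} to $|u|$, we get
\begin{equation}\label{gard}
|Q(u,v)|\le C\int e(u)^{1/2}e(v)^{1/2},\qquad \re Q(u,u)\ge c\int e(u)-C\int|u|^2 .
\end{equation}
For a smooth real function $\chi$,
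\begin{equation}\label{comm}
([L,\chi]u)(v)=Q(\chi u,v)-Q(u,\chi v)=\int\cjg d\chi\otimes u,(\nabla+\beta)v\cjd-\cjg(\nabla+\alpha)u,d\chi\otimes v\cjd .
\end{equation}

As in \cite{LS}, the truncations $u_N=\min(1,N/|u|)u$ lie in $H^1\cap L^\infty$ and tend to $u$ in $\mc H$, since $e(u-u_N)\le Ce(u)1_{|u|>N}$. By \eqref{pt}, a uniformly bounded sequence converging in $H^1$ converges in $\mc H$. Hence smooth sections are dense in $\mc H$, and those with compact support in the interior are dense among the elements with zero trace.

\subsection{Gluing and doubling}
Fix $h\in C_c^\infty(\Gamma)$, $0\le h<1$, whose support is a finite nonempty union of disjoint closed arcs, with $h>0$ in their interiors. Using a collar, attach to $M_j$ the region
\[
\{(s,t)\in\Gamma\times(-1,0];\ t\ge-h(s)\}.
\]
This gives a smooth surface with boundary $\widehat M_j$. Let $\mathfrak o$ be its orientation line bundle. Both $E_j$ and $\cc^n\otimes\mathfrak o$ are trivial over $M_j$, so we may identify them unitarily. Since $U(n)$ is connected, we can make the two identifications agree over a neighbourhood of $\supp h$ in $\Gamma$. On the added region we take the metric $ds^2+dt^2$ and $A=\alpha=\beta=V=0$.

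Let $\Sigma_j$ be the orientation cover of $\widehat M_j$, with the two points over each boundary point identified. It is a closed connected oriented surface with an involution $\sigma$, and $\Sigma_j/\sigma=\widehat M_j$. Let $\Sigma_j^\circ$ be the complement of the fixed set of $\sigma$. The metric and the coefficients lift to $\sigma$-invariant ones, and \eqref{adm} holds on $\Sigma_j$. Finite energy sections on $\widehat M_j$ with zero trace correspond to \emph{odd} functions $u\in\mc H(\Sigma_j)$, meaning $u\circ\sigma=-u$. An equation for an odd function need only be tested against odd functions.

Let $W$ be the preimage of the interior of the added region. It is a common open subset of $\Sigma_1^\circ$ and $\Sigma_2^\circ$, on which $L_1=L_2=-\Delta$. Put
\[
\mc S_j=\{u\in\mc H(\Sigma_j)\text{ odd};\ L_ju\text{ has compact support in }W\}.
\]
We call $(u_1,u_2)\in\mc S_1\times\mc S_2$ a \emph{pair} if $u_1=u_2$ on $W$. In that case $L_1u_1=L_2u_2$. The next proposition is the only use we make of the boundary data.

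\begin{prop}\label{pairs}
If $\mc C^\Gamma_{L_1}=\mc C^\Gamma_{L_2}$, every element of $\mc S_1$ or $\mc S_2$ belongs to a pair.
\end{prop}
\begin{proof}
View $u_1\in\mc S_1$ as a section on $\widehat M_1$. Its restriction to $M_1$ is a solution with trace supported in $\supp h$. Let $u_2$ be a solution on $M_2$ with the same Cauchy data, and extend it by $u_1$ to $\widehat M_2$. Extending both by zero to $t<-h(s)$, we see from the equality of the traces at $t=0$ that $u_2$ has finite energy and zero trace on $\pl\widehat M_2$. Given a test section $v_2$ in the interior of $\widehat M_2$, choose a test section $v_1$ in the interior of $\widehat M_1$ equal to $v_2$ for $t\le0$. The equality of the Neumann values gives $Q_2(u_2,v_2)=Q_1(u_1,v_1)$, so $u_2\in\mc S_2$. The other case is symmetric.
\end{proof}

We now use the following facts, for which see \cite{AIM}. A bounded measurable conformal structure has isothermal charts, which are quasiconformal and form a holomorphic atlas. Quasiconformal maps preserve null sets and $H^1_{\rm loc}$, obey the chain rule, and have Jacobians in $L^{1+\eps}_{\rm loc}$ for some $\eps>0$.

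Thus $\Sigma_j$ is a Riemann surface and $\sigma$ is antiholomorphic. The quantities $Q$ and $\int e(u)$ depend on $g$ and $V$ only through the conformal class and the densities $V^+dv_g$, $V^0dv_g$. From now on we use the holomorphic atlas and any smooth conformal metric, keeping these densities fixed. We still have $\mu\in L^1$, and by H\"older's inequality $\alpha,\beta\in L^p$ with a smaller $p>2$. The space $\mc H$ is unchanged, being the completion of $H^1\cap L^\infty$. Finally \eqref{gard} persists, because $H^1$ embeds compactly in the $L^2$ space of either volume form.

\subsection{Comparison with harmonic functions}
We work in a region of $\Sigma=\Sigma_j$ where the metric is Euclidean. For a disc $B$ of radius $r$, let $tB$ be the concentric disc of radius $tr$, and let $[u]_B=(|B|^{-1}\int_B|u|^2)^{1/2}$. If $r$ is small and $v$ is supported in $\overline B$, the Sobolev inequality for $|v|$ and \eqref{gard} give
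\begin{equation}\label{coer}
r^{-1}\|v\|_{L^4}^2\le C\int e(v)\le C'\re Q(v,v).
\end{equation}
So the Dirichlet problem on small discs is solvable, by the Lax--Milgram lemma.

\begin{lemma}\label{local}
Let $r$ be small, $w\in\mc H$, $b$ smooth, and $0\le G\in L^2$. Assume that
\[
|(Lw+\Delta b)(v)|\le\int G\,(|v|^2+r^2e(v))^{1/2}
\]
for all $v\in\mc H$ supported in $3B$. With $N=[w]_{3B}+r^2[\Delta b]_{3B}$, we have
\begin{equation}\label{cacc}
\Big(\int_{2B}e(w)\Big)^{1/2}+r^{-1/2}\|w\|_{L^4(2B)}\le C\big(N+r^2[G]_{3B}\big),
\end{equation}
and there is a harmonic function $H$ on $2B$ such that
\begin{equation}\label{harm}
[w-b-H]_{2B}\le C\big(\mu(2B)^{1/2}N+r^2[G]_{3B}\big).
\end{equation}
\end{lemma}
\begin{proof}
Take a cutoff $\theta\in C_c^\infty(3B)$ equal to $1$ on $2B$, with $|d\theta|\le C/r$. We have $Q(\theta w,\theta w)=Q(w,\theta^2w)+([L,\theta]w)(\theta w)$. By \eqref{coer} and \eqref{comm},
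\[
\int e(\theta w)\le C\int_{3B}\big(G+|\Delta b|+r^{-2}|w|\big)\big(|w|+r\,e(\theta w)^{1/2}\big).
\]
Young's inequality and \eqref{coer} give \eqref{cacc}.

Let $f\in C_c^\infty(2B)$ with $r\|f\|_{L^2}=1$. Solve $-\Delta\eta=f$ in $2B$ with zero boundary value, and extend $\eta$ by zero. By $H^2$ regularity and scaling, $\|\eta\|_{L^\infty}+r^{1/2}\|d\eta\|_{L^4}\le C$. Hence $\int e(\eta)\le C$ and $|(Lw+\Delta b)(\eta)|\le Cr^2[G]_{3B}$. Moreover
\[
Q(w,\eta)-\int\cjg dw,d\eta\cjd=\int\cjg(\nabla+\alpha)w,(A+\beta)\eta\cjd+\cjg(A+\alpha)w,d\eta\cjd+\cjg Vw,\eta\cjd .
\]
By \eqref{pt} and H\"older's inequality, this is at most $C\mu(2B)^{1/2}$ times the left side of \eqref{cacc}. So $|\int\cjg d(w-b),d\eta\cjd|$ is bounded by the right side of \eqref{harm}. Therefore the functional $f\mapsto\int\cjg d(w-b),d\eta\cjd$ is represented by some $R\in L^2(2B)$, and $[R]_{2B}$ obeys the same bound. Taking $f=-\Delta\eta$ with $\eta\in C_c^\infty(2B)$ shows that $H=w-b-R$ is harmonic.
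\end{proof}

\section{Carleman estimates}\label{s2}

We consider one operator $L$ on $\Sigma$; everything applies to $L^*$ as well. We write $P\lessapprox P'$ if for every $\eps>0$ one has $P\le C_\eps\tau^\eps P'$ for all large $\tau$.

\subsection{Weights}
Let $Z\ne\Sigma$ be compact. A \emph{weight} for $Z$ is a function $\vp\in C^\infty(\Sigma,\rr)$ which is subharmonic and Morse near $Z$. We call it a \emph{harmonic weight} if it is also harmonic near $Z$. Fix an open set $X\supset Z$, with $\overline X\neq\Sigma$, such that these properties hold near $\overline X$.

An open Riemann surface carries a holomorphic $1$-form without zeros \cite[\S26]{Fo}. Its local primitives are charts which differ by translations, and we choose the metric to be $|dz|^2$ in these charts near $\overline X$. We denote the Riemannian distance on $\Sigma$ by $|z-\xi|$. For $\tau\ge1$, set
\[
\la=\Lambda(\tau+\tau^2|d\vp|^2)^{1/2},\qquad r=1/\la,\qquad B_z=B(z,r(z)).
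\]
We have $|d\la|\le C\Lambda\tau$. So we can fix $\Lambda\geq1$ such that
\begin{equation}\label{slow}
|dr|\le\tfrac1{100},\qquad \la(\xi)\le\la(z)\big(1+\la(z)|z-\xi|\big),\qquad|{\rm Hess}\,\la|\le C\la^3 .
\end{equation}
If $\omega>0$ and $|d\log\omega|\le C\la$, then $\omega$ is comparable to $\omega(z)$ on $6B_z$. This applies to $\la$ and to $e^{\pm\tau\vp}$. For such $\omega$, Fubini's theorem gives
\begin{equation}\label{fub}
C^{-1}\|\omega f\|_{L^2}^2\le\int\omega(z)^2[f]_{tB_z}^2\,dz\le C\|\omega f\|^2_{L^2},\qquad \tfrac12\le t\le3 .
\end{equation}
For $v\in\mc H$ and a bounded antilinear functional $f$ on $\mc H$, define
\[
|v|_\tau=(|v|^2+r^2e(v))^{1/2},\qquad \|v\|_{\pm\vp}=\big\|e^{\pm\tau\vp}|v|_\tau\big\|_{L^2(\Sigma)},\qquad
\|f\|^*_{\pm\vp}=\sup_{v\ne0}\frac{|f(v)|}{\|v\|_{\mp\vp}} .
\]
The norms $\|\cdot\|_{\pm\vp}$ are Hilbert norms. By the Riesz theorem there is $G\ge0$ with
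\begin{equation}\label{G}
|f(v)|\le\int G|v|_\tau\quad\text{for all }v,\qquad \|e^{\tau\vp}G\|_{L^2}=\|f\|_\vp^* .
\end{equation}

\begin{lemma}\label{hardy}
If $f$ is Lipschitz with compact support in $X$, then $\|\la e^{\tau\vp}f\|_{L^2}\le C_0\|e^{\tau\vp}df\|_{L^2}$, with $C_0$ independent of $\tau\ge1$.
\end{lemma}
\begin{proof}
With $v=e^{\tau\vp}f$, integration by parts gives
\[
\|e^{\tau\vp}df\|_{L^2}^2=\int|dv|^2+(\tau^2|d\vp|^2+\tau\Delta\vp)|v|^2 .
\]
It remains to bound $\tau\int|v|^2$. Take a vector field $Y$ equal to the radial field near each critical point of $\vp$ in $\overline X$. As $\vp$ is Morse, $|Y|\le C|d\vp|$ and $1\le{\rm div}\,Y+C|d\vp|^2$ on $X$. Hence $\tau\int|v|^2\le C\int(\tau|d\vp||v||dv|+\tau|d\vp|^2|v|^2)$, which suffices.
\end{proof}

We shall convexify $\tau\vp$ by the logarithmic potential of $\mu$, averaged at scale $r$. Fix $\delta\in(0,1)$ with $10C_0\sqrt\delta\le1$, and put
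\[
m(z)=1+\int_\Sigma\frac{r(\xi)^2}{(r(\xi)+\delta|z-\xi|)^4}\,\mu(\xi)\,d\xi .
\]

\begin{lemma}\label{conv}
The following hold uniformly on $\Sigma$ as $\tau\to\infty$.
\begin{enumerate}
\item[(i)] $\la(z)^2\mu(2B_z)\le Cm$ on $3B_z$, $|d\log m|\le8\sqrt\delta\,\la$, and $m=o(\la^2)$.
\item[(ii)] If $\mu(B(z,s))\le Cs^2$ for all $s>0$, then $\int_{B(z,s)}m\le C's^2$ for $s\ge\tau^{-1/2}$.
\item[(iii)] There is $\psi\in C^2(\Sigma,\rr)$ with $\Delta\psi=m$ on $X$, $|d\psi|=o(\la)$ and $|\psi|=o(\log\tau)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $\ell=|z-\xi|$. The first claim of (i) follows from \eqref{slow}. The logarithmic derivative of the kernel in $z$ is at most $4\min(\delta\la(\xi),1/\ell)$. If $\la(z)\ell\ge\delta^{-1/2}$, then $1/\ell\le\sqrt\delta\la(z)$. Otherwise $\delta\la(\xi)\le2\sqrt\delta\la(z)$ by \eqref{slow}. This gives the second claim. The kernel is at most $C(r(z)+\ell)^{-2}$, so
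\[
r(z)^2m(z)\le\tau^{-1}+C\int(1+\sqrt\tau\,\ell)^{-2}\mu(\xi)\,d\xi .
\]
This tends to $0$ uniformly because $\mu\in L^1$.

The integral of the kernel in $z$ is bounded, and the kernel is at most $C\tau^{-1}\ell^{-4}$. Hence $\int_\Sigma m\le C$ and
\begin{equation}\label{mass}
\int_{B(z,s)}m\le C\Big(s^2+\mu(B(z,2s))+s^2\tau^{-1}\int_{\ell>2s}\ell^{-4}\mu(\xi)\,d\xi\Big).
\end{equation}
Under the assumption of (ii) the last integral is $O(s^{-2})$, which proves (ii).

Fix a smooth function $\nu$ of integral $1$ supported off $\overline X$, and solve $\Delta\psi=m-\nu\int m$ with the Green function of $\Sigma$. As $m$ is Lipschitz, $\psi\in C^2$, and
\[
|\psi(z)|\le C\int(1+|\log\ell|)\,m(\xi)\,d\xi,\qquad|d\psi(z)|\le C\int\ell^{-1}m(\xi)\,d\xi .
\]
Split the second integral at $\ell=Tr(z)$. By (i) and \eqref{slow}, $|d\psi(z)|\le(C_T\,o(1)+C/T)\la(z)$ for every $T$, so $|d\psi|=o(\la)$. Split the first integral at $\ell=\tau^{-2}$ and $\ell=s$. Since $m\le C\tau^2$, \eqref{mass} gives
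\[
\limsup_{\tau\to\infty}\frac{\sup|\psi|}{\log\tau}\le C\big(s^2+\sup_z\mu(B(z,2s))\big)
\]
for every small $s$. Let $s\to0$.
\end{proof}

\subsection{The estimate}
Fix a radial function $0\le\rho\in C_c^\infty(\{|\xi|<1\})$ of integral $1$. For $z\in X$ set
\[
\til w(z)=\int w(z+r(z)\xi)\rho(\xi)\,d\xi=\int\la(z)^2\rho\big(\la(z)(\xi-z)\big)w(\xi)\,d\xi .
\]
This operation fixes harmonic functions. By \eqref{slow}, $|\til w(z)|+r(z)^2|\Delta\til w(z)|\le C[w]_{B_z}$. For smooth $b$ we have $|d\til b|+\la|b-\til b|\le Cb^\sharp$, where
\[
b^\sharp(z):=\sup_{B_z}|db|+r(z)|\Delta b(z)| .
\]
In the next statement, $b$ will later be a smoothed jump. Only $db$, and not $b$, has to be supported in $Z$.

\begin{prop}\label{carl}
Let $\vp$ be a weight for $Z$. Let $w\in\mc H$ and $b\in C^\infty(\Sigma,\cc^n)$, with $w$ and $db$ supported in $Z$. Put $k=\til w-\til b$ and
\[
\mc R=\|Lw+\Delta b\|^*_\vp+\|e^{\tau\vp}m^{1/2}b^\sharp\|_{L^2}.
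\]
Then, uniformly in $w$ and $b$,
\begin{equation}\label{c1}
\big\|e^{\tau\vp}\big(\la|w|+\la|\til w|+|dk|+|\Delta k|+\la^2|w-b-k|\big)\big\|_{L^2(X)}\lessapprox\mc R .
\end{equation}
If $\vp$ is a harmonic weight, then also $\|e^{\tau\vp}dk\|_{L^s(X)}\lessapprox\mc R$ for each $2\le s<\infty$.
\end{prop}
\begin{proof}
Let $\phi=\tau\vp+K\psi$, where $K\ge1$ will be fixed below. Take $\tau$ so large, depending on $K$, that $Km\le\la^2$ and $K|d\psi|\le\sqrt\delta\la$. Write $\|f\|=\|e^\phi f\|_{L^2}$. The constants $C$ below do not depend on $K$. For large $\tau$, the functions $\til w$, $dk$ and $w-b-k$ are supported in a fixed compact subset of $X$. Let $G$ be given by \eqref{G} for $f=Lw+\Delta b$, and set
\[
I_1=\|m^{1/2}\la w\|,\qquad I_2=\|\Delta k\|+\|\la^2(w-b-k)\|,\qquad I_3=\|m^{1/2}b^\sharp\| .
\]

Apply Lemma \ref{local} on $B_z$ and write $w-b=H+R$. On $\frac12B_z$ we have $k=H+\til R$, so $\Delta k=\Delta\til R$ and $w-b-k=R-\til R$. By \eqref{harm} and Lemma \ref{conv}(i),
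\[
\big[\,|\Delta k|+\la^2|w-b-k|\,\big]_{\frac12B_z}\le C\la(z)^2[R]_{2B_z}\le C\big[m^{1/2}(\la|w|+r|\Delta b|)+G\big]_{3B_z}.
\]
Integrating with \eqref{fub} gives
\begin{equation}\label{I2}
I_2\le C(I_1+I_3+\|G\|).
\end{equation}

The operator $T=e^\phi\pl_{\bar z}e^{-\phi}$ satisfies $[T^*,T]=\frac12\Delta\phi$. Thus $\int\Delta\phi\,|f|^2e^{2\phi}\le2\|\pl_{\bar z}f\|^2$ for $f\in C_c^\infty(X)$. Apply this to $\pl_zk$ and $\pl_z\bar k$. Since $\Delta\phi\ge Km$ on $X$,
\begin{equation}\label{dk}
\|m^{1/2}dk\|\le CK^{-1/2}I_2 .
\end{equation}

Next apply Lemma \ref{hardy} to $m^{1/2}e^{K\psi}\til w$. We have $|d\log(m^{1/2}e^{K\psi})|\le5\sqrt\delta\la\le\la/(2C_0)$, so the term containing this derivative is absorbed. This gives
\[
\|m^{1/2}\la\til w\|\le2C_0\|m^{1/2}d\til w\|\le C(K^{-1/2}I_2+I_3).
\]
Since $w=\til w+(w-b-k)+(b-\til b)$ and $m^{1/2}\le K^{-1/2}\la$, we obtain
\[
I_1\le C(K^{-1/2}I_2+I_3).
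\]
Insert this in \eqref{I2} and fix $K$ large. Then $I_1$, $I_2$, $\|m^{1/2}dk\|$ and $\|m^{1/2}\la\til w\|$ are all at most $C(I_3+\|G\|)$. As $m\ge1$ and $e^{K|\psi|}\lessapprox1$, \eqref{c1} follows.

If $\vp$ is harmonic, write locally $\vp=\re\Phi$ with $\Phi$ holomorphic. Then $4\pl_{\bar z}(e^{\tau\Phi}\pl_zk)=e^{\tau\Phi}\Delta k$, and likewise for $\bar k$. The interior $H^1$ estimate for $\pl_{\bar z}$ and the embedding $H^1\subset L^s$ give the last claim.
\end{proof}

\begin{coro}\label{cor}
For large $\tau$ and all $w\in\mc H$ supported in $Z$,
\begin{equation}\label{c2}
\|w\|_\vp\le\|Lw\|_\vp^* .
\end{equation}
If $\vp$ is a harmonic weight, $z_0\in Z$ and $B=B(z_0,\tau^{-1/2}\log\tau)$, then
\begin{equation}\label{c3}
\big\|e^{\tau\vp}|w|_\tau\big\|_{L^2(B)}\lessapprox\tau^{-1}\|Lw\|^*_\vp .
\end{equation}
\end{coro}
\begin{proof}
Take $b=0$, so that $k=\til w$ and $\mc R=\|Lw\|_\vp^*$. By \eqref{cacc},
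\begin{equation}\label{c4}
[\,|w|_\tau]_{B_z}\le C[\,|w|+\tau^{-1}G\,]_{3B_z}.
\end{equation}
With \eqref{fub} and \eqref{c1} this gives $\|w\|_\vp\lessapprox\tau^{-1/2}\mc R$, hence \eqref{c2}.

For $s>2$, apply Lemma \ref{hardy} to $|\til w|^{s/2}$ with parameter $s\tau/2$. We get $\tau\int e^{s\tau\vp}|\til w|^s\le C_s\int e^{s\tau\vp}|\til w|^{s-2}|d\til w|^2$. By H\"older's inequality and Proposition \ref{carl}, $\|e^{\tau\vp}\til w\|_{L^s}\lessapprox\tau^{-1/2}\mc R$. Therefore $\|e^{\tau\vp}\til w\|_{L^2(2B)}\lessapprox\tau^{-1+1/s}\mc R$, and $s$ is arbitrary. Also $\|e^{\tau\vp}(w-\til w)\|_{L^2}\lessapprox\tau^{-1}\mc R$ by \eqref{c1}. Square \eqref{c4} and integrate against $e^{2\tau\vp}$ over $z\in\frac32B$ to get \eqref{c3}.
\end{proof}

We shall also use these estimates in dual form. By the Hahn--Banach theorem, for either choice of sign,
\begin{equation}\label{HB}
\begin{gathered}
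\text{if }|f(v)|\le N\|L^*v\|^*_{\mp\vp}\text{ for all $v\in\mc H$ supported in $Z$,}\\
\text{then $Lw=f$ in the interior of $Z$ for some $w\in\mc H$ with }\|w\|_{\pm\vp}\le N .
\end{gathered}
\end{equation}

\subsection{Runge approximation and frames of solutions}

\begin{lemma}\label{runge}
{\rm(i)} A solution of $Lu=0$ on a connected open set which vanishes on a nonempty open subset vanishes identically.

{\rm(ii)} Let $B\subset\Sigma^\circ$ be a small closed coordinate disc. Any $u\in\mc H$ with $Lu=0$ near $B$ is a limit in $L^2(B)$ of elements of $\mc S$ which solve the equation near $B$.
\end{lemma}
\begin{proof}
(i) By connectedness it suffices to show that a solution on $\{|z|<3t\}$ which vanishes near $0$ vanishes on $\{|z|<t\}$. Let $\theta\in C_c^\infty(\{|z|<2t\})$ equal $1$ for $|z|\le t$. Then $\theta u$ is supported in an annulus, where $\vp=-\log|z|$ is a weight. By \eqref{c2} and \eqref{comm}, $\||z|^{-\tau}\theta u\|_{L^2}\le C\tau t^{-\tau}$. Let $\tau\to\infty$.

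(ii) Fix a nonempty $\sigma$-invariant open set $D\Subset W$ with $\overline D\cap B=\emptyset$. We work with odd functions only. On these, $L$ satisfies the Fredholm alternative by \eqref{gard}. Let $f\in L^2(B)$ be orthogonal to all odd $u'$ with $Lu'\in C_c^\infty(D)$. In particular $f'=f-f\circ\sigma$ is orthogonal to $\ker L$, so $L^*v=f'$ has an odd solution.

Any odd $\eta\in C_c^\infty(D)$ orthogonal to $\ker L^*$ is of the form $Lu'$, and then $(\eta,v)=(u',f')=0$. So $v$ agrees on $D$ with an element of $\ker L^*$, which we subtract. By (i), $v=0$ outside $B\cup\sigma B$. Thus $v_0=1_Bv$ lies in $\mc H$ and $L^*v_0=f$. Finally $(u,f)=Q(u,v_0)=0$.
\end{proof}

Solutions need not be continuous, so the next lemma requires an argument.

\begin{lemma}\label{frame}
Let $1\le q<2$. Near each point of $\Sigma^\circ$, some $n\times n$ matrix $U$ with columns in $\mc S$ satisfies $LU=0$, is invertible a.e., and has $U^{-1}\in W^{1,q}$.
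\end{lemma}
\begin{proof}
Let $\eps>0$ be small, and let $B$ be a small disc of radius $t$ around the point. Solve $L(\Id+R)=0$ in $2B$ with $R$ supported in $\overline{2B}$. By \eqref{pt}, \eqref{gard} and \eqref{coer}, $[R]_B\le C\mu(2B)^{1/2}$. So for small $t$ we have $\mu(B)\le\eps^2$, and Lemma \ref{runge} gives $U$ with $LU=0$ near $\overline B$ and $[U-\Id]_B\le\eps$.

Fix $x\in\frac12B$. For a small $\vartheta$, let $B_l=B(x,\vartheta^lt/2)$ and $\eps_l=\mu(B_l)^{1/2}\le\eps$. We construct invertible constant matrices $P_l$ such that $\delta_l=[UP_l-\Id]_{B_l}$ is $O(\eps)$, starting from $P_0=\Id$, for which $\delta_0\le2\eps$.

Given $P_l$, \eqref{harm} provides a harmonic matrix $H$ with $[UP_l-H]_{\frac23B_l}\le C\eps_l$. Interior estimates for $H-\Id$ give
\[
|H(x)-\Id|\le C(\delta_l+\eps_l),\qquad |H-H(x)|\le C\vartheta(\delta_l+\eps_l)\ \text{ on }B_{l+1}.
\]
Set $P_{l+1}=P_lH(x)^{-1}$. Then $\delta_{l+1}\le C\vartheta\delta_l+C\vartheta^{-1}\eps_l$. Fix $\vartheta$ with $C\vartheta\le\frac12$. For small $\eps$ the induction continues, and
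\[
\sum_l\delta_l\le C\Big(\eps+\sum_l\eps_l\Big),\qquad \sup_l|P_l|\le C\exp\Big(C\sum_l\eps_l\Big).
\]

Let $\mu^*$ be the Hardy--Littlewood maximal function of $1_B\mu$. Then $\eps_l\le\min(\eps,C\vartheta^l\mu^*(x)^{1/2})$. Splitting the sum as in Hedberg's inequality \cite{He}, we get $\sum\eps_l\le C+C\eps\log(2+\mu^*(x))$. If $x$ is a Lebesgue point of $U$ and $\mu^*(x)<\infty$, then $U(x)P_l\to\Id$. So $U(x)$ is invertible and
\[
|U(x)^{-1}|\le C(2+\mu^*(x))^{C\eps}.
\]
Since $\mu^*$ is in weak $L^1$, we get $U^{-1}\in L^s(\frac12B)$ for any prescribed $s<\infty$ by taking $\eps$ small. Finally $U^{-1}$ is the limit of $(U^*U+\eps'\Id)^{-1}U^*$ as $\eps'\to0$. The derivatives of these matrices are bounded by $C(1+|U|)^2(1+|U^{-1}|)^4|dU|$, which lies in $L^q$ if $s$ is large.
\end{proof}

\section{Identification of the surface and the coefficients}\label{s3}

We now assume $\mc C_{L_1}^\Gamma=\mc C_{L_2}^\Gamma$.

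\subsection{Identifying the surface}

\begin{prop}\label{surface}
There is a biholomorphism $\kappa:\Sigma_1\to\Sigma_2$ which is the identity on $W$ and commutes with $\sigma$.
\end{prop}
\begin{proof}
Fix $o\in W$, and let $D\Subset W$ be the union of a small disc around $o$ and its image under $\sigma$. Let $\vp_1$ be a real $\sigma$-invariant harmonic function on $\Sigma_1\setminus\{o,\sigma o\}$. Let $\vp_2$ be the harmonic function on $\Sigma_2\setminus D$ equal to $\vp_1$ on $\pl D$; it is also $\sigma$-invariant. We claim that $\vp_1(x)=\vp_2(x)$ for all $x\in W\setminus\overline D$.

Given $\eps>0$, choose a weight $\phi_1$ for $Z=\Sigma_1\setminus D$ with $\Delta\phi_1>0$ and $|\phi_1-\vp_1|<\eps$ on $Z$. Exchanging $x$ and $\sigma x$ if necessary, assume $\phi_1(\sigma x)\le\phi_1(x)$. In a chart centred at $x$, Taylor's formula gives a holomorphic polynomial $P$ with $P(0)=\phi_1(x)$ and $\re P\le\phi_1-c|z|^2$ near $0$. Let $v=\theta_0e^{\tau P}v_0$, where $v_0$ is a unit vector and $\theta_0$ is a cutoff with small support, equal to $1$ near $x$. Then $\|L_1v\|^*_{-\phi_1}$ is exponentially small.

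By \eqref{c2} for $L_1^*$ and \eqref{HB}, there is $w$ with $L_1w=L_1v$ off $\overline D$ and $\|w\|_{-\phi_1}$ exponentially small. The function $u_1=(v-w)-(v-w)\circ\sigma$ lies in $\mc S_1$. Since $w$ is harmonic near $x$ and $\sigma x$, we can use the mean value property there on discs of radius $1/\tau$. For large $\tau$ we obtain
\[
|u_1(x)|\ge\tfrac12e^{\tau(\vp_1(x)-\eps)},\qquad\|e^{-\tau\vp_1}(|u_1|+|du_1|)\|_{L^2(W\setminus D)}\le C\tau e^{\eps\tau}.
\]

Complete $u_1$ to a pair $(u_1,u_2)$. Take $\theta\in C_c^\infty(\Sigma_2\setminus\overline D)$ equal to $1$ outside a thin collar of $\pl D$. We choose this collar in $W$, away from $x$, and so that $|\vp_1-\vp_2|<\eps$ on it. Let $\phi_2$ be a weight for $\supp\theta$ with $|\phi_2+\vp_2|<\eps$ there. By \eqref{c2},
\[
\|e^{\tau\phi_2}\theta u_2\|_{L^2}\le\|e^{\tau\phi_2}[\Delta,\theta]u_1\|_{L^2}\le C\tau e^{3\eps\tau}.
\]
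Hence $|u_2(x)|\le C\tau^2e^{\tau(\vp_2(x)+4\eps)}$. As $u_1(x)=u_2(x)$, we get $\vp_1(x)\le\vp_2(x)+5\eps$. Letting $\eps\to0$, and repeating with $-\vp_1$, proves the claim.

Let $\Phi$ be a nonconstant meromorphic function on $\Sigma_1$ with poles only at $o,\sigma o$, and assume it is \emph{real}, meaning $\Phi\circ\sigma=\overline\Phi$. Apply the claim to $\re\Phi$ and $\re\Phi^2$. It shows that the restrictions to $W$ of $d\Phi=2\pl\re\Phi$ and of $d(\Phi^2)$ extend to meromorphic forms on $\Sigma_2$. So $\Phi|_W=d(\Phi^2)/(2d\Phi)$ extends meromorphically to $\Sigma_2$.

Any meromorphic function with poles only at $o,\sigma o$ is a complex combination of two real ones. By the Riemann--Roch theorem, every meromorphic function on $\Sigma_1$ is a quotient of two functions with such poles. The same holds with the indices exchanged. Thus continuation from $W$ is a $\cc$-isomorphism of the function fields of $\Sigma_1$ and $\Sigma_2$, and it is therefore induced by a biholomorphism $\kappa$. Meromorphic functions separate points, so $\kappa=\Id$ on $W$. Then $\kappa\sigma=\sigma\kappa$ on $W$, and hence everywhere.
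\end{proof}

From now on $\Sigma_1=\Sigma_2=\Sigma$.

\subsection{Holomorphic phases}

\begin{lemma}\label{phase}
Let $z_0\in\Sigma^\circ$. There is a chart $\zeta$, whose domain is disjoint from its image under $\sigma$, with $\zeta(z_0)=1$ and the following properties. Its range contains $\{|\zeta|\le1\}$ and an annulus
\[
\mc A=\{\zeta=e^{i(x+iy)};\ |x|\le\pi,\ |y|\le y_0\}.
\]
There are a nonempty $\sigma$-invariant open set $D\Subset W$ with $\overline D\cap\mc A=\emptyset$, and a $\sigma$-invariant harmonic weight $\vp$ for $Z=\Sigma\setminus D$, such that
\begin{equation}\label{saddle}
cy^2-Cx^2\le\vp\le Cy^2-cx^2\quad\text{on }\mc A,\qquad c>0.
\end{equation}
\end{lemma}
\begin{proof}
Take a topological disc in $\Sigma^\circ/\sigma$ which contains the image of $z_0$ and meets $W/\sigma$. Lift it and map the lift conformally onto a round disc. There is a circle in this disc through $z_0$ and a point of $W$, and we normalize it to be $|\zeta|=1$. Choose $o,o'\in W$ in the chart with $|\zeta(o)|<1<|\zeta(o')|$. Let $D$ be a union of small discs around $o,o',\sigma o,\sigma o'$, and take $y_0$ small. The function $\Phi_0=\zeta+\zeta^{-1}-2$ has real part $2\cos x\cosh y-2$, which satisfies \eqref{saddle}.

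Let $\Sigma'$ be $\Sigma$ with these four points removed. We use two facts about open Riemann surfaces \cite[\S\S25--26]{Fo}. Finite jets of a holomorphic function can be prescribed at finitely many points. A function holomorphic near a compact set whose complement has no relatively compact component is a uniform limit there of global holomorphic functions.

The second fact applies in $\Sigma'$ to a slight enlargement of $\mc A\cup\sigma\mc A$. Approximate $\Phi_0$ near $\mc A$ and $\overline{\Phi_0\circ\sigma}$ near $\sigma\mc A$. Correct the $1$-jets at $z_0,\sigma z_0$ by a small combination of four fixed functions. Then symmetrize by $\Phi\mapsto\frac12(\Phi+\overline{\Phi\circ\sigma})$. This gives a real holomorphic $\Phi$ on $\Sigma'$ with $|\Phi-\Phi_0|\le\eps|\zeta-1|^2$ on $\mc A$, where $\eps$ is as small as we wish.

Choose a real holomorphic $\Psi$ with double zeros at $z_0,\sigma z_0$, and with $d\Psi\ne0$ at the other zeros of $d\Phi$ in $Z$. Let $t\in\rr\setminus\{0\}$. At a critical point of $\Phi+t\Psi$ in $Z\setminus\{z_0,\sigma z_0\}$, we have $d\Psi\ne0$ and $d\Phi/d\Psi=-t$. Such a point is nondegenerate unless $-t$ is one of the countably many critical values of $d\Phi/d\Psi$. For a suitable small $t$, take $\vp=\re(\Phi+t\Psi)$ near $Z$, and extend it smoothly and invariantly to $\Sigma$.
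\end{proof}

\subsection{Identifying the values of solutions}
Call $z_0$ a \emph{regular point} of $u\in\mc H$ if, for a vector $u(z_0)$ and all small $s$,
\begin{equation}\label{reg}
\int_{B(z_0,s)}\big(\mu+e(u)\big)\le Cs^2,\qquad[u-u(z_0)]_{B(z_0,s)}\le Cs .
\end{equation}
Almost every point is regular. Indeed, the first bound holds a.e. by Lebesgue's theorem. It bounds the means of $|du|\le|\nabla u|+|A||u|$ on these discs wherever the means of $|u|^2$ are bounded. The second bound then follows from the Sobolev--Poincar\'e inequality for $W^{1,1}\subset L^2$, summed over dyadic radii. Note that \eqref{reg} is preserved under linear combinations.

\begin{prop}\label{values}
Let $(u_1,u_2)$ be a pair, and let $z_0\in\Sigma^\circ$ be a regular point of $u_1$ and of $u_2$. Then $u_1(z_0)=0$ if and only if $u_2(z_0)=0$.
\end{prop}
\begin{proof}
By symmetry, assume $u_2(z_0)=0$. We use the objects of Lemma \ref{phase}; both $\vp$ and $-\vp$ are harmonic weights for $Z$. Let $\chi_0$ equal $1$ on $\{|\zeta|\le1\}\setminus\mc A$ and $0$ outside $\{|\zeta|\le1\}\cup\mc A$. On $\mc A$ let $\chi_0=\chi_*(\sqrt\tau y)$, where $\chi_*$ is smooth and real, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[1,\infty)$. Set
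\[
\chi=\chi_0+\chi_0\circ\sigma,\qquad b=(\chi_0-\chi_0\circ\sigma)\,u_1(z_0),\qquad f_j=[L_j,\chi]u_j .
\]

\emph{Step 1: the size of the sources.} By \eqref{comm},
\[
|f_2(v)|\le\int G_2|v|_\tau,\qquad|(f_1+\Delta b)(v)|\le\int G_1|v|_\tau .
\]
Here $G_j$ is supported in $\mc A\cup\sigma\mc A$, and
\[
G_j=C|d\chi|\big(\la|u_j-u_j(z_0)|+\mu_j^{1/2}|u_j(z_0)|+e_j(u_j)^{1/2}\big)\quad\text{on }\mc A,
\]
with the same formula on $\sigma\mc A$ using $\sigma z_0$.

Let $B^*$ be the union of the discs of radius $\tau^{-1/2}\log\tau$ around $z_0$ and $\sigma z_0$. The functions $|d\chi|$ and $b^\sharp$ are $O(\sqrt\tau)$. They are supported in the strip $|y|\le C\tau^{-1/2}$ and its image under $\sigma$. By \eqref{saddle}, on these strips $e^{\tau\vp}$ is bounded, and it is $O(\tau^{-\infty})$ outside $B^*$. On $B^*$ we have $\la\le C\sqrt\tau\log\tau$. So \eqref{reg} and Lemma \ref{conv}(ii) give
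\begin{equation}\label{src}
\|e^{\tau\vp}G_j\|_{L^2(B^*)}\lessapprox1,\qquad\|e^{\tau\vp}G_j\|_{L^2(\Sigma\setminus B^*)}=O(\tau^{-\infty}),\qquad\|e^{\tau\vp}m^{1/2}b^\sharp\|_{L^2}\lessapprox1,
\end{equation}
where $m$ is built from $\mu_1$.

\emph{Step 2: correcting $\chi u_2$.} By \eqref{src} and Corollary \ref{cor} for $L_2^*$ and $-\vp$, we have $|f_2(v)|\lessapprox\tau^{-1}\|L_2^*v\|^*_{-\vp}$ for $v$ supported in $Z$. By \eqref{HB} there is $w_2$ with
\[
L_2w_2=f_2\ \text{ off }\overline D,\qquad\|w_2\|_\vp\lessapprox\tau^{-1}.
\]
Since $f_2$ is odd and $\vp$ is invariant, we may replace $w_2$ by its odd part. Fix an invariant cutoff $\theta$ which vanishes near $\overline D$, with $1-\theta$ compactly supported in $W\setminus(\mc A\cup\sigma\mc A)$. Then
\[
L_2(\chi u_2-\theta w_2)=\chi L_2u_2-[L_2,\theta]w_2
\]
has compact support in $W$. So $u_2'=\chi u_2-\theta w_2$ lies in $\mc S_2$.

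\emph{Step 3: passing to $L_1$.} Complete $u_2'$ to a pair $(u_1',u_2')$, and let $w_1=\chi u_1-u_1'$. On $W$ we have $w_1=\theta w_2$, so $w_1$ is supported in $Z$. The members of a pair have the same source, so
\[
L_1w_1=f_1+[L_2,\theta]w_2 .
\]
The last term is supported in $W$, where the norms attached to $L_1$ and $L_2$ agree. By \eqref{comm}, $\|[L_2,\theta]w_2\|_\vp^*\le C\tau\|w_2\|_\vp\lessapprox1$. With \eqref{src}, this gives $\mc R\lessapprox1$ in Proposition \ref{carl} for $L_1$, $w_1$ and $b$. Thus $k=\til w_1-\til b$ satisfies
\begin{equation}\label{kk}
\|e^{\tau\vp}dk\|_{L^4}+\|e^{\tau\vp}\til w_1\|_{L^2}\lessapprox1 .
\end{equation}

\emph{Step 4: the jump.} For $y_0/2\le y\le y_0$ and large $\tau$ we have $\til b(x,y)-\til b(x,-y)=u_1(z_0)$. That is,
\[
u_1(z_0)=\til w_1(x,y)-\til w_1(x,-y)-\int_{-y}^y\pl_yk(x,t)\,dt .
\]
Average over these $y$ and over $|x|\le\tau^{-1/2}$. On $\Pi=\{|x|\le\tau^{-1/2},\,|y|\le y_0\}$, \eqref{saddle} gives $e^{-\tau\vp}\le Ce^{-c\tau y^2}$. So by \eqref{kk} the terms containing $\til w_1$ are exponentially small. Also $\|e^{-\tau\vp}\|_{L^{4/3}(\Pi)}\le C\tau^{-3/4}$. Therefore
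\[
|u_1(z_0)|\le C\tau^{1/2}\int_\Pi|dk|+O(\tau^{-\infty})\lessapprox\tau^{1/2}\tau^{-3/4}=\tau^{-1/4}.
\]
Letting $\tau\to\infty$ gives $u_1(z_0)=0$.
\end{proof}

\begin{coro}\label{gauge}
There is a $\sigma$-invariant matrix function $F$ on $\Sigma^\circ$, equal to $\Id$ on $W$, with $F,F^{-1}\in W^{1,q}_{\rm loc}$ for all $q<2$, such that $u_2=Fu_1$ a.e. for every pair. If $u$ is a finite energy solution of $L_1u=0$ on a small disc in $\Sigma^\circ$, then $Fu$ has locally finite energy for $L_2$ on that disc, and $L_2(Fu)=0$ there.
\end{coro}
\begin{proof}
Take $U_1$ as in Lemma \ref{frame}. Complete its columns to pairs, which gives a matrix $U_2$, and set locally $F=U_2U_1^{-1}$. Given a pair $(u_1,u_2)$ and a.e. $z_0$, apply Proposition \ref{values} to the pair $u_j-U_jU_1(z_0)^{-1}u_1(z_0)$, $j=1,2$. It gives $u_2(z_0)=F(z_0)u_1(z_0)$.

This property determines $F$ a.e. So the local definitions agree, $F$ is invariant, and $F=\Id$ on $W$. The regularity of $F$ follows from Lemma \ref{frame}, with $q$ close to $2$, and the product rule. Exchanging the indices gives $F^{-1}$.

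For the last claim, approximate $u$ in $L^2$ on a smaller disc by solutions $u_1^l\in\mc S_1$, using Lemma \ref{runge}. By \eqref{cacc} they converge in $L^4_{\rm loc}$. Since $F\in L^4_{\rm loc}$, the $L_2$-solutions $u_2^l=Fu_1^l$ converge to $Fu$ in $L^2_{\rm loc}$. By \eqref{cacc} again, they converge locally in energy.
\end{proof}

\subsection{Identifying the connection and the potential}
Put $\gamma_j=\frac12(\alpha_j-\beta_j^*)$, where $\beta_j^*$ is obtained by taking the adjoint of each component of $\beta_j$.

\begin{prop}\label{par}
On $\Sigma^\circ$ we have
\begin{equation}\label{dF}
dF=F(A_1+\gamma_1)-(A_2+\gamma_2)F .
\end{equation}
\end{prop}
\begin{proof}
Work in a chart where a pair satisfies $L_ju_j=0$. Let $x$ be either real coordinate. By \eqref{comm},
\[
L_j(xu_j)=f_j,\qquad f_j:=-2(\nabla_j+\gamma_j)_{\pl_x}u_j\in L^2 .
\]
Let $z=0$ be a Lebesgue point of $f_1,f_2$ in the $L^2$ sense and of $F$ in the $L^4$ sense. On $B=B(0,t)$, solve $L_1R=f_1$ with $R$ supported in $\overline B$. By \eqref{coer}, $t^{-1/2}\|R\|_{L^4}\le Ct^2$. Hence, as $t\to0$,
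\[
[R]_B+[FR]_B=O(t^2),\qquad[FR-F(0)R]_B=o(t^2).
\]
Corollary \ref{gauge}, applied to $xu_1-R$, shows that $L_2(FR)=f_2$ in $B$.

Apply \eqref{harm} on $\frac14B$ to $R$ and to $FR$, with $b=-\frac14|z|^2f_j(0)$ and $G=|f_j-f_j(0)|$. Since $\mu_j(B)\to0$, both $R+\frac14|z|^2f_1(0)$ and $FR+\frac14|z|^2f_2(0)$ are within $o(t^2)$ of harmonic functions, in the norm $[\,\cdot\,]_{\frac12B}$. So the same is true of $|z|^2(f_2(0)-F(0)f_1(0))$. By scaling, the distance from $|z|^2$ to the harmonic functions is $ct^2$ with $c>0$. Thus $f_2(0)=F(0)f_1(0)$.

We conclude that $(\nabla_2+\gamma_2)(FU_1)=F(\nabla_1+\gamma_1)U_1$ a.e., for $U_1$ as in Lemma \ref{frame}. This is \eqref{dF}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{general}]
Use the Hilbert--Schmidt norm on matrices. As $A_1,A_2$ are skew-Hermitian, \eqref{dF} gives $|d\log(1+|F|)|\le C(|\gamma_1|+|\gamma_2|)\in L^p$. By Morrey's inequality $F$ is bounded, and then $dF\in L^2$ by \eqref{dF}. The same holds for $F^{-1}$.

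Let $S_j=\frac12(\alpha_j+\beta_j^*)$. The form $Q_j$ has the shape $\int\cjg(d+P)u,(d+P')v\cjd+\cjg V_ju,v\cjd$ with $P=A_j+\gamma_j+S_j$ and $P'^*=-A_j-\gamma_j+S_j$. By \eqref{dF}, the form $Q_2(Fu,(F^*)^{-1}v)$ is obtained from $Q_1$ on replacing $S_1,V_1$ by $F^{-1}S_2F$, $F^{-1}V_2F$. Subtracting the integrands gives
\begin{equation}\label{diff}
Q_2(Fu,(F^*)^{-1}v)-Q_1(u,v)=\int\tr\big(S\cdot d(uv^*)+R\,uv^*\big).
\end{equation}
Here $S=F^{-1}S_2F-S_1\in L^p$ and $R=F^{-1}V_2F-V_1+R'$. The term $R'$ is a sum of products of an $L^2$ and an $L^p$ function, and it vanishes if $S_1=S_2=0$.

Take $U=U_1$ from Lemma \ref{frame} with $q=p/(p-1)$. Then $RU\in L^1$ by \eqref{pt}. The expression \eqref{diff} vanishes when $u$ is a column of $U$ and $v\in H^1\cap L^\infty$ is supported in the neighbourhood given by that lemma. Let $\Theta$ be a smooth matrix function supported there. Let $\theta_N=\theta((|U|+|U^{-1}|)/N)$, where $\theta\in C_c^\infty(\rr)$ equals $1$ near $0$. Since $dU=\nabla_1U-A_1U$ is square integrable where $|U|$ is bounded, we have $\theta_NU^{-1}\Theta\in H^1\cap L^\infty$. Take its rows as $v^*$ and sum over the columns of $U$:
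\[
\int\tr\big(S\cdot d(\theta_N\Theta)+R\,\theta_N\Theta\big)=0 .
\]
As $N\to\infty$, $\theta_N\to1$ boundedly and $d\theta_N\to0$ in $L^q$. So $\int\tr(S\cdot d\Theta+R\Theta)=0$. By a partition of unity and approximation, \eqref{diff} vanishes for all $u,v\in H^1\cap L^\infty$ with compact support in $\Sigma^\circ$.

If $\alpha_j=\beta_j=0$, this says that $V_1=F^{-1}V_2F$, and \eqref{dF} says that $\nabla_1=F^{-1}\nabla_2F$. Moreover $H=F^*F-\Id$ satisfies $dH=HA_1-A_1H$, so $|H|$ is locally constant. It vanishes on $W$, which meets every component of $\Sigma^\circ$. Thus $F$ is unitary.

The maps $\kappa$ and $F$ descend to $\widehat M_1$ and are the identity on the added region. They therefore restrict to $M_1$, with $\kappa(M_1)=M_2$, and are the identity on $\{h>0\}\subset\Gamma$. The factor $J$ appears on returning from the densities $V_jdv_{g_j}$ to the potentials $V_j$.

It remains to obtain the identity on all of $\Gamma$. Fix a small arc $I\Subset\Gamma$. We can choose $h$ positive on $I$ and at any given point of $\Gamma$. So it suffices to show that two such choices give the same maps $(\kappa,F)$ and $(\kappa',F')$ on $M_1$. The map $\kappa^{-1}\kappa'$ lifts to a holomorphic automorphism of the double of $M_1$ which fixes an arc, so $\kappa=\kappa'$. Then $F-F'$ solves \eqref{dF}. Hence $\log(1+|F-F'|/\eps)$ has gradient bounded in $L^2$ uniformly in $\eps$, and has zero trace on $I$. By Poincar\'e's inequality it is bounded in $L^2$ as $\eps\to0$, which forces $F=F'$.
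\end{proof}

\section{Potentials with form bound one}\label{s4}

We prove Theorem \ref{sharp}. The potential is a sum of small resonant wells, each of which forces a circular mean of every solution to be small. Let $M$ be the unit disc. For $0<\rho<\delta$ and $\ell=\log(\delta/\rho)$, define
\[
\eta(z)=\begin{cases}\ell+\frac12(1-|z|^2/\rho^2),&|z|\le\rho,\\ \max(0,\log(\delta/|z|)),&|z|>\rho,\end{cases}
\qquad\quad \omega=\frac{2}{\rho^2\eta}1_{|z|<\rho}\le\frac2{\rho^2\ell}1_{|z|<\rho}.
\]
Let $\mc M_xu$ be the mean of $u$ over the circle $|z-x|=\delta$. Green's formula gives
\begin{equation}\label{res}
\int du\cdot d\eta=\int\omega u\eta-2\pi\mc M_0u,\qquad u\in H^1 .
\end{equation}

At stage $k\geq1$ we choose $\delta=\delta_k$ and then $\rho=\rho_k$. Take the closed squares of a grid of side $2\delta_k$ which lie in the open disc. Let $\eta_k$ and $\omega_k$ be the sums of the translates of $\eta$ and $\omega$ to the centres $x$ of these squares. Since $0\le\eta\le\log(\delta/|z|)$ for $|z|<\delta$, we have $\|\eta_k\|_{L^2}\le C$. Let $T_k\ge0$ be the compact operator on $H^1(M)$ with quadratic form $\int\omega_k|f|^2$.

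Fix $\delta_k$ and let $\rho_k\to0$. Then $\omega_k\to0$ in $L(\log L)^t$ for each $0\le t<1$, its norm being $O(\ell^{t-1})$. Comparing the means of $f$ on the circles of radii $\rho$ and $\delta$, and using the Poincar\'e and trace inequalities, we get
\[
[f]_{B(x,\rho)}\le\big((\ell/2\pi)^{1/2}+C_\delta\big)\|f\|_{H^1(B(x,\delta))}.
\]
Thus $\limsup\|T_k\|\le1$. Also $\int\omega_k|f|^2\to0$ for bounded $f$, so $T_k^{1/2}\to0$ strongly. For a compact operator $T\ge0$ we have
\[
\|T+T_k\|\le\max(\|T\|,\|T_k\|)+\|T_k^{1/2}T^{1/2}\|,
\]
and the last term tends to $0$.

We can therefore choose inductively $\delta_k\le1/k$ with $\delta_k^2\|\sum_{j<k}\omega_j\|_{L^\infty}\le1/k$, and then $\rho_k$ such that
\begin{gather*}
\|T_j+\dots+T_k\|<1+1/j\quad(j\le k),\qquad\|\omega_k\|_{L(\log L)^{1-1/j}}\le2^{-k}\quad(j\le k),\\
\|\omega_k\|_{L^1}\|\eta_j\|_{L^\infty}^2\le2^{-k}\quad(j<k).
\end{gather*}
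Put $V^0=-\sum_k\omega_k$. Then $V^0\in L(\log L)^t$ for all $t<1$. Since $\omega_1+\dots+\omega_{j-1}$ is bounded, $V^0$ satisfies \eqref{adm} with $a=1+1/j$ for every $j$.

Let $u\in H^1(M)$ solve $(-\Delta+V^0+V')u=0$ with $V'$ bounded. Test the equation with each translate of $\eta$ at stage $k$. By \eqref{res},
\[
2\pi\sum_x|\mc M_xu|\le\int\Big(|V'|+\sum_{j<k}\omega_j\Big)|u|\eta_k+\int\sum_{j>k}\omega_j|u|\eta_k .
\]
The first term is at most $C(1+k^{-1}\delta_k^{-2})$. The second is at most
\[
\|\eta_k\|_{L^\infty}\Big(\sum_{j>k}\|\omega_j\|_{L^1}\Big)^{1/2}\Big(\int|V^0||u|^2\Big)^{1/2}\le C.
\]
Hence $\delta_k^2\sum_x|\mc M_xu|\to0$. By the Poincar\'e and trace inequalities on each square, the integral of $|u|$ over the union of the squares is at most
\[
C\delta_k\|du\|_{L^1}+C\delta_k^2\sum_x|\mc M_xu|,
\]
which tends to $0$. The squares exhaust the disc, so $u=0$. This proves Theorem \ref{sharp}.\qed

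\end{document}
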